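\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\Mod{\mathrm{Mod}}
\def\C{\mathcal C}
\def\cZ{\mathcal Z}
\def\Z{\mathbb Z}

\begin{document}

\title{Denominators and complexity of pseudo-Anosov translation lengths\\ on the complex of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Bowditch proved that translation lengths on the complex of curves are rational with bounded denominator. We show that for the closed surface of genus $g$ the largest denominator is exponential in $g$, and that the least power giving every pseudo-Anosov class a geodesic axis is doubly exponential in $g$. Thus Webb's upper bound is sharp. We also show that, when the surface is part of the input, distance in the complex of curves is NP-complete and translation length is PSPACE-complete.
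\end{abstract}

\section{Introduction}

Write $S=S_{g,n}$ for the oriented surface of genus $g$ with $n$ punctures, and $S_g$ when $n=0$. We always take $\xi(S)=3g-3+n\geqslant 2$. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves. Curves are the vertices of the complex of curves $\C(S)$, in which adjacency means disjointness, and $d$ denotes distance in its $1$-skeleton. The mapping class group $\Mod(S)$ acts by isometries, and $f\in\Mod(S)$ has asymptotic translation length
\[
\ell_\C(f)=\lim_{j\to\infty}\frac{d(\alpha,f^j\alpha)}{j},
\]
for any curve $\alpha$. We study which numbers arise in this way and how hard they are to compute.

By work of Masur and Minsky \cite{MM1}, the classes of positive length are exactly the pseudo-Anosov ones. Bowditch \cite{Bo} showed that there is an integer $m\geqslant1$, depending only on $S$, such that $f^m$ preserves a bi-infinite geodesic for every pseudo-Anosov $f$. Let $m(S)$ be the least such integer. All translation lengths lie in $\frac1{m(S)}\Z$, and we let $Q(S)$ be the largest of their denominators in lowest terms.

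Gadre and Tsai \cite{GT} proved that the smallest positive length on $S_g$ has order $1/g^2$. Their examples give $Q(S_g)\geqslant (g^2+g-4)/4$, and we know of no earlier examples whose denominators grow faster than quadratically. In the other direction, Webb \cite{We1} proved that $m(S)\leqslant\exp(\exp(K'\xi(S)))$ for a constant $K'$. He also showed that the exponential bound on slices of tight geodesics behind this estimate is sharp, but this gives no lower bound for $Q(S)$ or $m(S)$. We determine the growth of both.

\begin{theorem}\label{main}
There are constants $0<a_1<a_2$ such that, for all large $g$,
\[
e^{a_1g}\leqslant Q(S_g)\leqslant e^{a_2g}
\qquad\text{and}\qquad
\exp(e^{a_1g})\leqslant m(S_g)\leqslant\exp(e^{a_2g}).
\]
\end{theorem}

The lower bounds come from a stronger statement. For large rationals, the size of the denominator is the only obstruction to being a translation length, up to the constant in the exponent.

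\begin{theorem}\label{rationals}
Let $q\geqslant2$, $g\geqslant 28\lceil\log_2q\rceil+17$ and $n\geqslant 0$. Every $r\in\frac1q\Z$ with $r\geqslant q^2$ equals $\ell_\C(f)$ for some pseudo-Anosov $f\in\Mod(S_{g,n})$.
\end{theorem}

Large denominators also occur at bounded length. As a result, the set of lengths has gaps far smaller than the gap at $0$ found by Gadre and Tsai.

\begin{theorem}\label{nearone}
For all large $g$ there is an integer $T\geqslant 2^{g^{1/6}}$ such that $1$ and $1+1/T$ are both translation lengths on $\C(S_g)$.
\end{theorem}

Algorithms for $d$ are due to Leasure \cite{Le}, Shackleton \cite{Sh}, Webb \cite{We1} and Birman--Margalit--Menasco \cite{BMM}, among others. Bell and Webb \cite{BW} compute $d$ and $\ell_\C$ in polynomial time on each fixed surface. Baroni \cite{Ba} estimates $d$, up to multiplicative and additive errors, in time that is polynomial in the surface as well. We show that the exact problems have no such algorithms unless $\mathrm P=\mathrm{NP}$.

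\begin{theorem}\label{complexity}
Let a triangulated closed oriented surface of genus at least $2$ be part of the input. Give curves by normal coordinates in binary, and mapping classes by sequences of flips.
\begin{enumerate}
\item Given curves $\alpha,\beta$ and an integer $r$, deciding whether $d(\alpha,\beta)\leqslant r$ is NP-complete.
\item Given a pseudo-Anosov class $f$ and a rational $r>0$, deciding whether $\ell_\C(f)\leqslant r$ is PSPACE-complete.
\end{enumerate}
\end{theorem}

All the lower bounds use Theorem~\ref{realize}. It turns a periodic sequence of graphs, with rules saying which cycles in consecutive graphs are compatible, into a pseudo-Anosov class whose length is known exactly. The genus does not depend on the period. A graph of rank $k+1$ can store $k$ bits in the choice of a long cycle. Such a graph also has short cycles, which store almost nothing and are compatible with most other short cycles. The constructions of Section~\ref{lower} are designed so that geodesics cannot exploit them indefinitely.

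Forcing geodesics by large subsurface projections is a standard idea. It gives exact distances in \cite{IJK,AT} and exact integer translation lengths in \cite{BK}. Here we leave the geodesic exponentially many choices at each step. Our upper bounds rest on the tight geodesic methods of \cite{Bo,We1,BW}, and the upper bound for $m(S_g)$ is Webb's.

\section{The complex of curves}

A constant is \emph{universal} if it does not depend on $S$. Geodesic triangles in $\C(S)$ are $\delta$-slim for a universal $\delta\geqslant3$; see for instance \cite{HPW}. By subadditivity,
\begin{equation}\label{subadd}
d(\alpha,f^j\alpha)\geqslant |j|\,\ell_\C(f)
\end{equation}
for every curve $\alpha$ and integer $j$. We use the lower bound of Gadre and Tsai in the following form.

\begin{theorem}[\cite{GT}]\label{gt}
Every pseudo-Anosov $f\in\Mod(S)$ has $\ell_\C(f)\geqslant 1/(200\chi(S)^2)$.
\end{theorem}

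Let $Y\subset S$ be a proper connected subsurface with essential boundary and $\xi(Y)\geqslant2$. A curve $\alpha$ \emph{cuts} $Y$ if it cannot be isotoped off $Y$. It then has a non-empty projection $\pi_Y(\alpha)\subset\C(Y)$ \cite{MM2}. The quantity $d_Y(\alpha,\beta)=\operatorname{diam}(\pi_Y(\alpha)\cup\pi_Y(\beta))$ satisfies the triangle inequality. If $\alpha$ is disjoint from a curve $\omega\in\C(Y)$, then every element of $\pi_Y(\alpha)$ is within distance $1$ of $\omega$.

\begin{theorem}[Bounded geodesic image \cite{MM2,We2}]\label{bgi}
There is a universal integer $M$ such that $d_Y(\alpha,\beta)\leqslant M$ whenever all vertices of some geodesic from $\alpha$ to $\beta$ cut $Y$.
\end{theorem}

\begin{lemma}\label{gates}
Let $Y_t$, $t\in\Z$, be subsurfaces as above, and let $\cZ_t$ be the set of curves that do not cut $Y_t$. Suppose that for all $t$,
\begin{enumerate}
\item[(a)] $\cZ_t\cap\cZ_{t+1}=\emptyset$;
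\item[(b)] $d_{Y_t}(\alpha,\beta)>3M$ for all $\alpha\in\cZ_{t-1}$ and $\beta\in\cZ_{t+1}$.
\end{enumerate}
If $s<t<u$, then every geodesic from a curve $\alpha\in\cZ_s$ to a curve $\beta\in\cZ_u$ meets $\cZ_t$. Consequently
\[
d(\alpha,\beta)=\min\Big\{\sum_{t=s}^{u-1}d(\alpha_t,\alpha_{t+1}) : \alpha_t\in\cZ_t,\ \alpha_s=\alpha,\ \alpha_u=\beta\Big\}.
\]
\end{lemma}

\begin{proof}
We use induction on $u-s$. Let $\alpha'$ be a curve of $\cZ_{t-1}$ closest to $\alpha$. We claim that a geodesic from $\alpha$ to $\alpha'$ avoids $\cZ_t$. If $s=t-1$, this is (a). If $s<t-1$ and the geodesic contains $\zeta\in\cZ_t$, then by induction its segment from $\alpha$ to $\zeta$ meets $\cZ_{t-1}$. By (a) it does so strictly before $\zeta$, contrary to the choice of $\alpha'$.

Theorem~\ref{bgi} now gives $d_{Y_t}(\alpha,\alpha')\leqslant M$. In the same way $d_{Y_t}(\beta',\beta)\leqslant M$ for some $\beta'\in\cZ_{t+1}$. By (b) we get $d_{Y_t}(\alpha,\beta)>M$, so every geodesic from $\alpha$ to $\beta$ meets $\cZ_t$. The formula follows by repeatedly subdividing a geodesic.
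\end{proof}

\section{Chains of graphs}\label{chains}

Our graphs are finite and non-empty, and may have loops and multiple edges. A \emph{cycle} is an embedded circle, regarded as a set of edges. Every component is assumed to contain a cycle. The first Betti number is written $b_1$.

\begin{definition}
A \emph{chain} consists of graphs $G_t$, $t\in\Z$, and for each $t$ a finite list of \emph{blocks}. A block is a pair $(A,B)$, where $A$ is a non-empty set of edges of $G_t$ and $B$ is a non-empty set of edges of $G_{t+1}$. The graphs and blocks are required to repeat with some \emph{period} $P\geqslant1$. The \emph{width} of the chain is
\[
W=\max_t\Big(b_1(G_t)+b_1(G_{t+1})+\sum_{(A,B)}(|A|+|B|-1)\Big),
\]
where the sum is over the blocks between $G_t$ and $G_{t+1}$.
\end{definition}

Cycles $c\subset G_t$ and $c'\subset G_{t+1}$ are \emph{compatible} if there is no block $(A,B)$ such that $c$ meets $A$ and $c'$ meets $B$. A \emph{route} is a sequence of cycles $c_s,\dots,c_u$ with $c_t\subset G_t$. A \emph{break} in a route is an incompatible pair of consecutive terms, and a \emph{run} is a route without breaks. Let $b(u)$ be the least number of breaks in a route from $G_0$ to $G_u$.

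Thicken each $G_t$ to a compact oriented surface $N_t$, periodically in $t$. A homotopically non-trivial closed curve in $N_t$ is homotopic to a unique immersed loop in $G_t$. The set of edges used by this loop is the \emph{support} of the curve. Every support contains a cycle.

\begin{lemma}\label{embed}
Let $S=S_{g,n}$ with $g\geqslant W+2$, and fix a non-separating curve $\omega$ in $S$. For each $t$ there are orientation-preserving embeddings $\iota_t^+:N_t\to S$ and $\iota_{t+1}^-:N_{t+1}\to S$ with the following properties.
\begin{enumerate}
\item The complement of each image is connected, has genus at least $2$, and contains $\omega$ as a non-separating curve. Non-trivial simple closed curves are sent to curves of $S$.
\item If $\alpha\subset N_t$ and $\alpha'\subset N_{t+1}$ are non-trivial simple closed curves, then $d(\iota_t^+\alpha,\iota_{t+1}^-\alpha')\in\{1,2\}$.
\item This distance is $1$ if $\alpha$ and $\alpha'$ are compatible cycles. It is $2$ if their supports meet $A$ and $B$ respectively, for some block $(A,B)$.
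\end{enumerate}
\end{lemma}

\begin{proof}
Start with $G_t\sqcup G_{t+1}$. For each block $(A,B)$, mark a new interior point on every edge of $A$ and of $B$, and identify these points to a single vertex. The resulting graph $\Lambda$ has $b_1(\Lambda)\leqslant W$.

Thicken $\Lambda$ to an oriented surface $\Sigma$. At the old vertices use the cyclic orders of $N_t$ and $N_{t+1}$. Thicken the vertex of a block $(A,B)$ to a square, which the edges of $A$ cross as disjoint horizontal segments and the edges of $B$ cross as disjoint vertical segments. This embeds each of $G_t$ and $G_{t+1}$ in $\Sigma$, and they meet only in the squares. Their thin neighborhoods are copies of $N_t$ and $N_{t+1}$. In each vertex disc, square or band of $\Sigma$, every component of the complement of $N_t$ reaches $\partial\Sigma$. The same holds for $N_{t+1}$.

Glue a single connected surface $\Sigma'$, of genus $g'\geqslant2$ with $n$ punctures, to all of $\partial\Sigma$. If $\Sigma$ has $\nu$ components, total genus $h$ and $e$ boundary circles, the result has genus $g'+h+e-\nu$. Since $h+e-\nu\leqslant b_1(\Sigma)\leqslant W$, we can choose $g'$ to make the genus $g$. Identify the result with $S$ so that $\omega$ is a non-separating curve of $\Sigma'$.

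A disc, once-punctured disc or annulus of $S$ with boundary in the interior of $\Sigma$ cannot contain $\Sigma'$, so it lies in $\Sigma$. Hence non-trivial simple closed curves of $\Sigma$ are curves of $S$, which completes (1). It also follows that two such curves are isotopic in $S$ only if they are isotopic in $\Sigma$ and, by the bigon criterion, that their intersection numbers in $S$ and in $\Sigma$ agree.

The immersed loops representing $\alpha$ and $\alpha'$ remain immersed in $\Lambda$ and share no edge. So $\alpha$ and $\alpha'$ are not homotopic. Both are disjoint from $\omega$, and this proves (2).

Compatible cycles never enter the same square, so they are disjoint. If the supports meet $A$ and $B$, then the two loops have lifts to the planar tree $\widetilde\Lambda$ that pass through a common vertex, one horizontally and one vertically. The four ends of these lines lie in four different branches at the vertex and alternate around it. The lines therefore have linked ends, so $\alpha$ and $\alpha'$ cannot be homotoped apart. This proves (3).
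\end{proof}

\section{The realization theorem}

\begin{theorem}\label{realize}
Given a chain of period $P$ and width $W$, and $g\geqslant W+2$, there is a pseudo-Anosov $f\in\Mod(S_{g,n})$ with
\[
\ell_\C(f)=P+\theta,\qquad\text{where}\quad\theta=\lim_{j\to\infty}\frac{b(jP)}{j}.
\]
If $G_0$ is a single loop, there is also a curve $\alpha$ with $d(\alpha,f\alpha)=P+b(P)$.
\end{theorem}

\begin{proof}
Choose the embeddings of Lemma~\ref{embed} periodically in $t$. The images of $\iota_t^+$ and $\iota_t^-$ have connected complements with the same Euler characteristic, number of boundary circles and number of punctures. So there is an orientation-preserving homeomorphism $h_t$ of $S$ with $h_t\iota_t^+=\iota_t^-$. Let $X_t$ be the closure of the complement of $\iota_t^-(N_t)$. Both $\omega$ and $h_t\omega$ lie in $\C(X_t)$. After composing $h_t$ with a high power of a pseudo-Anosov map of $X_t$, extended by the identity, we have
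\begin{equation}\label{large}
d_{X_t}(\omega,h_t\omega)\geqslant 3M+3.
\end{equation}
Make these choices so that $h_{t+P}=h_t$.

Define $F_t$ for $t\in\Z$ by $F_0=\mathrm{id}$ and $F_t=F_{t-1}h_t$. Put
\[
f=F_P,\qquad \psi_t=F_t\iota_t^+=F_{t-1}\iota_t^-,\qquad Y_t=F_{t-1}X_t,\qquad\omega_t=F_t\omega.
\]
Then $\psi_{t+P}=f\psi_t$. The set $\cZ_t$ of curves not cutting $Y_t$ consists of the curves isotopic into $\psi_t(N_t)$.

The pair $(\psi_t,\psi_{t+1})$ is the image under $F_t$ of the pair $(\iota_t^+,\iota_{t+1}^-)$, so it has properties (2) and (3) of Lemma~\ref{embed}. In particular $\cZ_t\cap\cZ_{t+1}=\emptyset$. Curves of $\cZ_{t-1}$ are disjoint from $\omega_{t-1}$, and curves of $\cZ_{t+1}$ are disjoint from $\omega_t$. By \eqref{large}, $d_{Y_t}(\omega_{t-1},\omega_t)\geqslant3M+3$. Thus both hypotheses of Lemma~\ref{gates} hold.

Fix a cycle $c\subset G_0$ and put $\alpha=\psi_0(c)$, so that $f^j\alpha=\psi_{jP}(c)$. For $j\geqslant1$, let $b_c(jP)$ be the least number of breaks in a route from $c\subset G_0$ to $c\subset G_{jP}$. We claim that
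\begin{equation}\label{formula}
d(\alpha,f^j\alpha)=jP+b_c(jP).
\end{equation}
A route gives a sequence of curves in which each compatible step has length $1$ and each break has length $2$. This proves one inequality. For the other, take a sequence $\alpha_t\in\cZ_t$ attaining the minimum in Lemma~\ref{gates}. Choose a cycle $c_t$ in the support of each $\psi_t^{-1}(\alpha_t)$, with $c_0=c_{jP}=c$. Each $d(\alpha_t,\alpha_{t+1})$ is at least $1$, and it is $2$ at every break of this route. This proves \eqref{formula}.

Since $b(jP)\leqslant b_c(jP)\leqslant b(jP)+2$, the limit $\theta$ exists and $\ell_\C(f)=P+\theta$. This is positive, so $f$ is pseudo-Anosov. The last statement is \eqref{formula} with $j=1$.
\end{proof}

\subsection*{An effective version}

Triangulations in our algorithms need not be simplicial, and their vertices are not punctures. As in \cite{BW}, a mapping class $f$ is given by a sequence of flips followed by an isomorphism of the resulting triangulation with the original one. We write $\|f\|$ for the number of flips.

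The \emph{weight} of a curve or graph transverse to the triangulation is the number of times it crosses the edges. For a multicurve $\mu$, let $|\mu|$ be the least weight of a representative; a least weight representative is normal. Flipping the diagonal $e$ of a quadrilateral with consecutive sides $e_1,\dots,e_4$ replaces its normal coordinate by $\max(e_1+e_3,e_2+e_4)-e$. Hence coordinates for $f^{\pm1}\mu$ can be computed in polynomial time, and
\begin{equation}\label{growth}
|f^{\pm1}\mu|\leqslant3^{\|f\|}|\mu|.
\end{equation}

\begin{proposition}\label{effective}
From one period of a chain with $P\geqslant3$, one can compute in polynomial time a triangulated closed surface, a class $f$ and a curve $\alpha$ satisfying the conclusions of Theorem~\ref{realize}.
\end{proposition}

\begin{proof}
Perform the construction of Lemma~\ref{embed} on $\bigsqcup_{t\in\Z/P}G_t$ with all blocks at once, taking $g'=2$ and $n=0$. As $P\geqslant3$, the graphs $G_t$ and $G_{t+1}$ meet only in the squares of the blocks between them, and the proof of (1)--(3) is unchanged. We obtain a triangulated surface of polynomial size in which $\iota_t^+=\iota_t^-$ for every $t$. It remains to find maps $h_t$ supported on $X_t$ that satisfy \eqref{large}.

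Suppose $X_t$ has genus $h$ and $e$ boundary circles. On the closed surface of genus $h$, take $2h$ curves such that consecutive ones cross once and other pairs are disjoint. Add $e-1$ parallel copies of the first curve, and remove a disc from each of the $e$ complementary regions. This is a model of $X_t$ filled by two multicurves. The multicurves can be drawn on $X_t$ in polynomial time: cut both surfaces into the same polygon, using a canonical system of loops \cite{LPVV} and arcs running to the boundary circles. Twisting positively about one multicurve and negatively about the other gives a pseudo-Anosov map $\phi_t$ of $X_t$ \cite{Pe}. By \eqref{subadd} and Theorem~\ref{gt}, applied in $X_t$, we may take
\[
h_t=\phi_t^{N},\qquad N=200(3M+3)\chi(S)^2.
\]

Thus $f=h_1\cdots h_P$ is a product of polynomially many Dehn twists about curves of polynomial weight. Subdivide the triangulation so that each of these curves crosses each triangle at most once. A twist about such a curve, crossing $s$ triangles, is a sequence of at most $s^2$ flips inside the annulus formed by those triangles.
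\end{proof}

\section{Lower bounds}\label{lower}

A \emph{necklace with $k$ beads} is obtained from a circle of $k+1$ edges by doubling $k$ of them. The doubled pairs $\{e_a^0,e_a^1\}$, $1\leqslant a\leqslant k$, are the \emph{beads}, and the remaining edge is the \emph{clasp}. The cycles of a necklace are its beads and its \emph{long cycles} $[x]$, $x\in\{0,1\}^k$. Here $[x]$ consists of the clasp and the edges $e_a^{x_a}$.

\subsection{Denominators}

The next chain is made of overlapping tracks, each of finite duration. Long cycles are ferried one at a time from each track to the next, and beads are left behind.

\begin{proof}[Proof of Theorem~\ref{rationals}]
Put $k=\lceil\log_2q\rceil$ and choose distinct words $x^1,\dots,x^{q-1}\in\{0,1\}^k$. Write $r=P+p/q$ with integers $P$ and $1\leqslant p\leqslant q$. Then $P\geqslant q^2-1\geqslant p(q-1)$, so there are integers $t_i$, $i\in\Z$, with
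\[
t_0=0,\qquad t_{i+1}-t_i\geqslant q-1,\qquad t_{i+p}=t_i+P.
\]

\medskip\noindent\emph{Step 1: the chain.}
For $t_i\leqslant t<t_{i+2}$, the graph $G_t$ has a component that is a necklace with $k$ beads; these necklaces form \emph{track $i$}. For $1\leqslant j\leqslant q-2$, the graph with index $t_{i+1}+j$ has a further component, a single loop $s_{i,j}$. So every $G_t$ consists of two necklaces and at most one loop. The blocks between a component of $G_t$ and a component of $G_{t+1}$ are as follows.
\begin{enumerate}
\item Between necklaces on the same track, use $(\{e_a^0\},\{e_a^1\})$ and $(\{e_a^1\},\{e_a^0\})$ for each $a$.
\item From the necklace on track $i$ to $s_{i,j}$, use the block (edges not in $[x^j]$, $\{s_{i,j}\}$).
\item From $s_{i,j}$ to the necklace on track $i+1$, use the block ($\{s_{i,j}\}$, edges not in $[x^{j+1}]$).
\item For every other pair of components, use the block consisting of all their edges.
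\end{enumerate}
This chain has period $P$. Along a track, $[x]$ is compatible only with $[x]$, in either direction. The only compatible predecessor of $s_{i,j}$ is $[x^j]$ on track $i$, and its only compatible successor is $[x^{j+1}]$ on track $i+1$. There is no other way to change track.

Each $G_t$ has $b_1\leqslant2k+3$, and a necklace has $2k+1$ edges. Between consecutive graphs there are four pairs of necklaces, at most four pairs of a necklace and a loop, and at most one pair of loops. Hence
\[
W\leqslant2(2k+3)+4(4k+1)+4(2k+1)+1=28k+15\leqslant g-2.
\]

\medskip\noindent\emph{Step 2: the runs.}
We claim that the indices of any run lie in an interval $[t_i,t_{i+q})$. A run that starts or ends with a loop can be extended by one step, so assume that it starts on track $i$ and ends on track $i+a$. It uses loops $s_{i,j_1},s_{i+1,j_2},\dots,s_{i+a-1,j_a}$ in this order. Between two consecutive loops it stays on the same long cycle, so $j_2=j_1+1$, $j_3=j_2+1$, and so on. Therefore $a\leqslant q-2$, and the indices lie in $[t_i,t_{i+a+2})\subset[t_i,t_{i+q})$.

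Conversely, one run covers all of $[t_i,t_{i+q})$. It starts with $[x^1]$ on track $i$, uses the loops $s_{i+j-1,j}$ for $j=1,\dots,q-2$, and follows track $i+q-2$ to its end.

\medskip\noindent\emph{Step 3: the length.}
No run contains two of the indices $t_0,t_q,t_{2q},\dots$, so $b(t_{aq})\geqslant a$ for all $a\geqslant1$. Concatenating the runs of Step 2 gives equality. Taking $a=pj$, we get $b(qjP)=pj$ and $\theta=p/q$. Theorem~\ref{realize} gives a pseudo-Anosov class of length $P+p/q=r$.
\end{proof}

This proves the lower bounds in Theorem~\ref{main}. Indeed, Theorem~\ref{rationals} applies whenever $2\leqslant q\leqslant2^{g/28-2}$, so each such $q$ is the denominator of a translation length on $\C(S_g)$. All these $q$ divide $m(S_g)$, and $\log\operatorname{lcm}(1,\dots,q)$ is comparable to $q$ by Chebyshev's estimate.

\subsection{Distance}

We now specify blocks by labelling edges with sets of Boolean literals. For each literal $\lambda$ there is a block $(A,B)$, where $A$ consists of the edges of $G_t$ labelled $\lambda$ and $B$ of the edges of $G_{t+1}$ labelled with the negation $\bar\lambda$. We omit the block if $A$ or $B$ is empty.

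A cycle \emph{carries} the literals on its edges. It \emph{decides} a variable $z$ if it carries $z$ or $\bar z$, and it is \emph{contradictory in $z$} if it carries both. For two consecutive cycles in a run, in either order, we have:
\begin{itemize}
\item[$(*)$] If one decides $z$, the other is not contradictory in $z$. If both decide $z$, they give it the same truth value.
\end{itemize}
Also, two cycles that carry only literals true under a common assignment are compatible.

For a set $V$ of variables, the \emph{necklace on $V$} has one bead for each $z\in V$, with edges labelled $z$ and $\bar z$. For a non-empty set $C$ of literals, let $H(V,C)$ be a disjoint union of necklaces on $V$, one for each $\lambda\in C$, with clasp labelled $\lambda$.

Let $\Phi=C_1\wedge\dots\wedge C_l$ be a formula in conjunctive normal form in the variables $V\sqcup\{y_1,\dots,y_k\}$, where $k,l\geqslant1$ and the clauses are non-empty. Put $V_i=V\cup\{y_1,\dots,y_i\}$. The \emph{test} for $\Phi$ is the sequence of $k+l$ graphs
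\[
H(V_0,\{y_1,\bar y_1\}),\ \dots,\ H(V_{k-1},\{y_k,\bar y_k\}),\ H(V_k,C_1),\ \dots,\ H(V_k,C_l).
\]

\begin{lemma}\label{test}
Suppose a run consists of a cycle deciding all of $V$, followed by one cycle in each graph of the test. Then its last cycle decides all of $V_k$ and defines an assignment that satisfies $\Phi$ and agrees on $V$ with the first cycle. Conversely, given a satisfying assignment, each graph of the test has a cycle carrying only true literals.
\end{lemma}

\begin{proof}
If a cycle decides $V_{i-1}$, then by $(*)$ its successor in $H(V_{i-1},\{y_i,\bar y_i\})$ is not a bead. So the successor is long and decides $V_i$. By the same reasoning, the cycles in the graphs $H(V_k,C_j)$ are long. By $(*)$ all these cycles agree with a single assignment. The cycle in $H(V_k,C_j)$ carries a literal of $C_j$ on its clasp, so that literal is true. For the converse, choose a necklace whose clasp is true, and the true edge of each bead.
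\end{proof}

\begin{proof}[Proof of hardness in Theorem~\ref{complexity}(1)]
Given a formula $\Phi(y_1,\dots,y_k)$, take $V=\emptyset$. Form the chain of period $P=k+l+1$ in which $G_0$ is an unlabelled loop and $G_1,\dots,G_{P-1}$ is the test for $\Phi$. By Lemma~\ref{test}, $b(P)=0$ exactly when $\Phi$ is satisfiable. Proposition~\ref{effective} produces, in polynomial time, curves $\alpha$ and $f\alpha$ at distance $P+b(P)$. So $\Phi$ is satisfiable if and only if $d(\alpha,f\alpha)\leqslant P$.
\end{proof}

\subsection{Translation length}

In the last proof, beads were excluded because the run started at a single loop. To carry information from one period to the next, we must exclude beads without erasing the assignment.

Let $x=(x_1,\dots,x_k)$ be variables. For $1\leqslant i\leqslant k$, construct a graph $K_i$ as follows. Start with the necklace on $x$. Replace each of its edges by that edge, with its label, followed in series by $i-1$ new \emph{inner beads} labelled by the variables $x_1,\dots,x_{i-1}$. Take two disjoint copies of the result. Add the label $x_i$ to every edge of the first copy and $\bar x_i$ to every edge of the second. We call $K_1,\dots,K_k$ the \emph{filter} on $x$.

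\begin{lemma}\label{filter}
In a run through $K_1,\dots,K_k$, every cycle decides all of $x$. Conversely, given an assignment to $x$, each $K_i$ has a cycle carrying only true literals.
\end{lemma}

\begin{proof}
A cycle in $K_i$ is of one of three types.
\begin{enumerate}
\item[(a)] It is an inner bead, and so is contradictory in one of $x_1,\dots,x_{i-1}$.
\item[(b)] It follows a bead of the original necklace. Then it decides $x_1,\dots,x_i$ and is contradictory in some variable.
\item[(c)] It follows a long cycle of the original necklace. Then it decides all of $x$.
\end{enumerate}
Let $c_1,\dots,c_k$ be a run. The graph $K_1$ has no inner beads. If $c_i$ is not of type (a), it decides $x_1,\dots,x_i$, so $c_{i+1}$ is not of type (a) by $(*)$. Hence type (a) never occurs, and $c_k$ decides all of $x$.

Now argue backwards. If $c_{i+1}$ decides all of $x$, then $c_i$ is not contradictory in any variable, so it is of type (c) and decides all of $x$. For the converse, choose the copy whose added label is true, and the true edge at every bead.
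\end{proof}

\begin{proof}[Proof of hardness in Theorem~\ref{complexity}(2)]
A formula $\Phi(x,y)$ in conjunctive normal form, with $k$ variables in each of $x$ and $y$, defines a directed graph $\Gamma$ on $\{0,1\}^k$ whose edges are the satisfying pairs. Deciding whether $\Gamma$ has a directed cycle is the periodic satisfiability problem, which is PSPACE-complete \cite{Or}.

Take disjoint $k$-tuples of variables $x^{(i)}$, $i\in\Z$. Form a chain whose $i$-th period is the filter on $x^{(i)}$, followed by the test for $\Phi(x^{(i)},x^{(i+1)})$ with $V=x^{(i)}$. The graphs and blocks repeat with period $P=2k+l$.

By Lemmas~\ref{test} and \ref{filter} and $(*)$, a run containing $a$ consecutive whole periods assigns values to $a+1$ consecutive tuples, and these values form a walk of length $a$ in $\Gamma$. Conversely, every such walk gives a run through $a$ periods. If $\Gamma$ has a directed cycle, then $\theta=0$. If it does not, then every stretch of $2^k$ periods contains a break, and $\theta\geqslant2^{-k}$. So the class $f$ of Proposition~\ref{effective} has $\ell_\C(f)\leqslant P$ exactly when $\Gamma$ has a directed cycle.
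\end{proof}

\begin{proof}[Proof of Theorem~\ref{nearone}]
The chain of period $1$ with a single loop and no blocks gives length $1$.

Let $\Phi(x,y)$ say that $y=x+1$ for $k$-bit integers, without overflow. That is, not all $x_i$ equal $1$, and $y_i\neq x_i$ exactly when $x_1=\dots=x_{i-1}=1$. This has a conjunctive normal form of total length $O(k^2)$. The chain of the last proof then has period $P=O(k^2)$, and $O(k^3)$ edges and labels in each period. Since $\Gamma$ is a directed path on $2^k$ vertices, the largest number $T$ of terms in a run is finite, and $T\geqslant(2^k-1)P\geqslant2^k$.

Form a chain of period $1$ from the graph $G=\bigsqcup_{t\in\Z/P}G_t$. Use all the old blocks, and for each $t$ add the block (edges of $G_t$, edges of $G$ not in $G_{t+1}$). Its width is $O(k^5)$. Its runs are the runs of the old chain, placed at any starting index. Therefore $b(u)=\lceil(u+1)/T\rceil-1$ and $\theta=1/T$. For large $g$, apply Theorem~\ref{realize} with $k=\lceil g^{1/6}\rceil$.
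\end{proof}

\section{Upper bounds}

We recall some terminology from \cite{MM2,We1}. A \emph{multipath} is a sequence $\mu_0,\dots,\mu_k$ of multicurves in which consecutive terms have intersection number zero. It is \emph{filling} if $k\geqslant3$ and $\mu_i,\mu_j$ fill $S$ whenever $|i-j|\geqslant3$. It is \emph{tight at $i$} if $\mu_i$ is the boundary of the subsurface filled by $\mu_{i-1}$ and $\mu_{i+1}$, and \emph{tight} if this holds for $0<i<k$. A \emph{tight geodesic} is a tight multipath in which every choice of one component from each term is a geodesic. Any two curves are joined by a tight geodesic \cite[Lemma 4.5]{MM2}.

\subsection{Denominators}

\begin{theorem}[Webb {\cite[Theorem 6.2]{We1}}]\label{slices}
There is a universal $K$ with the following property. Let $\rho\geqslant0$, and let $\gamma$ lie on a geodesic from $\alpha$ to $\beta$, at distance more than $\rho+10\delta+1$ from both ends. Then at most $K^{\xi(S)}$ curves within $2\delta$ of $\gamma$ lie on tight geodesics that start within $\rho$ of $\alpha$ and end within $\rho$ of $\beta$.
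\end{theorem}

The following consequence is in the spirit of Bowditch's argument for rationality.

\begin{proposition}
$Q(S)\leqslant K^{\xi(S)}$.
\end{proposition}

\begin{proof}
Let $f$ be pseudo-Anosov, $\ell=\ell_\C(f)$ and $J=\lfloor K^{\xi(S)}\rfloor$. Choose $\alpha$ on a geodesic preserved by $f^{m(S)}$, and let $\rho=\max_{0\leqslant i\leqslant J}d(\alpha,f^i\alpha)$. Take a large multiple $N$ of $m(S)$ and put $\beta=f^N\alpha$, so that $d(\alpha,\beta)=N\ell$. Let $\pi$ be a geodesic from $\alpha$ to $\beta$ obtained by choosing components in a tight geodesic.

The ends of $f^i\pi$, $0\leqslant i\leqslant J$, are within $\rho$ of $\alpha$ and $\beta$. For large $N$, all these geodesics pass within $2\delta$ of a middle vertex of $\pi$, so two of them share a vertex by Theorem~\ref{slices}. Thus $f^j\pi(s)=\pi(t)$ for some $s,t$ and some $1\leqslant j\leqslant J$. By \eqref{subadd} and the triangle inequality through this vertex,
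\[
(N+j)\ell\leqslant d(\alpha,f^j\beta)\leqslant t+N\ell-s,\qquad
(N-j)\ell\leqslant d(f^j\alpha,\beta)\leqslant s+N\ell-t.
\]
Hence $j\ell=t-s$ is an integer.
\end{proof}

Together with Webb's bound on $m(S)$, this completes the proof of Theorem~\ref{main}.

\subsection{Algorithms}

From now on $S$ is closed and triangulated. One can decide whether a normal $1$-manifold is connected and essential \cite{AHT,EN}, and compute intersection numbers \cite[Theorem 1.1]{La}, in time polynomial in the size of the triangulation and the logarithms of the weights. The next lemma follows the argument of \cite[Section 4]{We1}, keeping track of weights.

\begin{lemma}\label{weights}
In a tight filling multipath $\mu_0,\dots,\mu_k$, every term satisfies $|\mu_j|\leqslant(12g)^{k^2}(|\mu_0|+|\mu_k|)$.
\end{lemma}

\begin{proof}
Fix $j\leqslant k-2$. Choose least weight representatives of $\mu_j$ and $\mu_k$ with as few crossings as possible. They are in minimal position, since exchanging the sides of an innermost bigon would preserve the total weight and remove crossings.

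Suppose first that $j\leqslant k-3$. Since the multipath is filling, every component of $\mu_i$ crosses $\mu_j$ for $i\geqslant j+2$. Let $A_i$ consist of one arc from each isotopy class of arcs of $\mu_i$ in $S\setminus\mu_j$. There are at most $6g-6$ of them. The graph $\mu_j\cup A_k$ has weight at most $|\mu_j|+|\mu_k|$.

Suppose that $\mu_j\cup A_{i+1}$ has been drawn with weight $w$, where $i\geqslant j+2$. Its complementary regions are discs, and $A_i$ can be realized by disjoint chords of these discs. Draw each chord parallel to the boundary of its disc, with weight at most $2w$. Then $\mu_j\cup A_i$ has weight at most $12gw$.

By tightness, $\mu_{j+1}$ consists of the essential boundary curves of a neighborhood of $\mu_j\cup A_{j+2}$. Therefore
\[
|\mu_{j+1}|\leqslant2(12g)^{k-j-2}(|\mu_j|+|\mu_k|).
\]
For $j=k-2$ this holds directly by tightness. So $|\mu_{j+1}|+|\mu_k|\leqslant(12g)^k(|\mu_j|+|\mu_k|)$, and the lemma follows by induction.
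\end{proof}

\begin{proof}[Proof of membership in Theorem~\ref{complexity}(1)]
By Hempel's inequality \cite{He},
\begin{equation}\label{hempel}
d(\alpha,\beta)\leqslant2+2\log_2(|\alpha|\,|\beta|),
\end{equation}
which is polynomial in the input. If the distance is at least $3$, a tight geodesic is a tight filling multipath, so its curves have coordinates with polynomially many bits by Lemma~\ref{weights}. If the distance is $2$, the middle term of a tight geodesic has weight at most $2(|\alpha|+|\beta|)$. Thus some geodesic is a certificate of polynomial size, and one can check in polynomial time that it is a path of length at most $r$.
\end{proof}

For translation lengths we need to control very long geodesics. As in \cite[Section 5]{We1} and \cite{BW}, we cover them by short tight multipaths.

\begin{lemma}\label{local}
Let $U$ be a set of curves, $R\geqslant1$ an integer, and $\mu_0,\dots,\mu_D$ a tight geodesic with $D\geqslant3$. Suppose its ends lie in $U$ and all its curves lie within $R$ of $U$. Then each $\mu_i$ with $0<i<D$ is a term of a tight filling multipath of length at most $26R+4$ with both ends in $U$.
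\end{lemma}

\begin{proof}
Choose components $\gamma_j\subset\mu_j$, and consider the geodesic segment formed by the $\gamma_j$ with $|j-i|\leqslant12R+2$. Extend it at each end, unless that end is $\gamma_0$ or $\gamma_D$, by a path of length at most $R$ to $U$. The resulting path has length at most $26R+4$, and this length exceeds the distance between its ends by at most $4R$.

While some subpath of length $k\geqslant3$ has ends at distance at most $2$, replace it by a geodesic. This shortens the path by at least $k/3$, so the lengths of all replaced subpaths sum to at most $12R$. A replaced subpath is not contained in the surviving part of the original geodesic segment. It can therefore remove edges from that part only at an extended end, and it removes at most $k$ of them. So the final path still contains, consecutively, all $\gamma_j$ with $|j-i|\leqslant2$. It is filling.

Replace $\gamma_{i-1},\gamma_i,\gamma_{i+1}$ by $\mu_{i-1},\mu_i,\mu_{i+1}$. We get a filling multipath that is tight at $\mu_i$. By \cite[Lemmas 3.2 and 3.3]{We1}, replacing a term by the boundary of the subsurface filled by its neighbors keeps a multipath filling and preserves tightness at the other terms. Do this once at each interior term other than $\mu_i$.
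\end{proof}

We now express $1/\ell_\C(f)$ as a maximal cycle mean in a finite graph. Strenner \cite{St} uses a formula of this kind for the arc complex.

\begin{proof}[Proof of membership in Theorem~\ref{complexity}(2)]
Let $\alpha$ be a curve crossing each edge at most once, and put $\kappa=200\chi(S)^2$. By \eqref{subadd} and Theorem~\ref{gt},
\begin{equation}\label{orbit}
|j|\leqslant\kappa\,d(\alpha,f^j\alpha)\qquad(j\in\Z).
\end{equation}
By \eqref{growth} and \eqref{hempel}, $d(\alpha,f\alpha)$ is polynomially bounded. So the orbit $U=\{f^j\alpha\}$ is a quasi-geodesic with polynomially bounded constants. By the Morse lemma, whose constant is polynomial in these \cite{GS}, every geodesic with ends in $U$ stays within a polynomially bounded distance $R$ of $U$. Set
\[
L=26R+4,\qquad J=\kappa(2L+1),\qquad B=(12g)^{L^2}\big(1+3^{\kappa L\|f\|}\big)E,
\]
where $E$ is the number of edges of the triangulation. Both $J$ and $\log B$ are polynomially bounded.

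Let $\Delta$ be the finite directed graph whose vertices are the connected essential normal curves of weight at most $B$. It has an edge $\gamma\to\gamma'$ labelled $j$ whenever $|j|\leqslant J$ and $\gamma$ has intersection number zero with $f^j\gamma'$. Let $\eta$ be the largest mean label of a closed walk in $\Delta$. It is attained on a simple cycle. We claim that $\eta=1/\ell_\C(f)$.

A closed walk at $\gamma$ with length $k$ and total label $s$ gives $d(\gamma,f^s\gamma)\leqslant k$. So $\eta\leqslant1/\ell_\C(f)$ by \eqref{subadd}.

Conversely, take a tight geodesic $\mu_0,\dots,\mu_D$ from $\alpha$ to $f^N\alpha$, with $N$ large. By Lemma~\ref{local}, each interior $\mu_i$ lies on a tight filling multipath of length at most $L$ from some $f^{j_i}\alpha$ to some $f^{j_i'}\alpha$. Put $j_0=0$ and $j_D=N$. By \eqref{orbit} we have $|j_i'-j_i|\leqslant\kappa L$ and $|j_{i+1}-j_i|\leqslant J$. Lemma~\ref{weights} and \eqref{growth} give $|f^{-j_i}\mu_i|\leqslant B$. Choosing a component of each $f^{-j_i}\mu_i$, we obtain a closed walk in $\Delta$ of length $D$ and total label $N$. Hence $\eta\geqslant N/d(\alpha,f^N\alpha)$, and the claim follows as $N\to\infty$.

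Thus $\ell_\C(f)\leqslant r$ exactly when $\Delta$ has a closed walk of mean label at least $1/r$ whose length is at most the number of vertices. Vertices have polynomial size, and edges can be tested in polynomial time. A nondeterministic machine can guess the walk one edge at a time, storing only its first vertex, current vertex, length and total label. This takes polynomial space, so the problem is in PSPACE by Savitch's theorem.
\end{proof}

Theorem~\ref{rationals} allows any number of punctures, and the upper bounds for $Q(S)$ and $m(S)$ hold in terms of $\xi(S)$. So Theorem~\ref{main} extends to the surfaces $S_{g,n}$ with $n/g$ bounded. The construction in Section~\ref{chains} uses handles to keep the complement of each graph connected, and punctures cannot play that role. This leaves the following open.

\begin{question}
For fixed $g$, is $Q(S_{g,n})$ bounded by a polynomial in $n$?
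\end{question}

\begin{thebibliography}{LPVV01}

\bibitem[AHT06]{AHT} I.~Agol, J.~Hass and W.~Thurston. The computational complexity of knot genus and spanning area. \emph{Trans. Amer. Math. Soc.}, 358:3821--3850, 2006.

\bibitem[AT14]{AT} T.~Aougab and S.~J. Taylor. Small intersection numbers in the curve graph. \emph{Bull. Lond. Math. Soc.}, 46:989--1002, 2014.

\bibitem[BK22]{BK} H.~Baik and C.~Kim. On translation lengths of pseudo-Anosov maps on the curve graph. arXiv:2212.09891.

\bibitem[Bar24]{Ba} F.~Baroni. Uniformly polynomial-time classification of surface homeomorphisms. arXiv:2402.00231.

\bibitem[BW16]{BW} M.~C. Bell and R.~C.~H. Webb. Polynomial-time algorithms for the curve graph. arXiv:1609.09392.

\bibitem[BMM16]{BMM} J.~Birman, D.~Margalit and W.~Menasco. Efficient geodesics and an effective algorithm for distance in the complex of curves. \emph{Math. Ann.}, 366:1253--1279, 2016.

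\bibitem[Bow08]{Bo} B.~H. Bowditch. Tight geodesics in the curve complex. \emph{Invent. Math.}, 171:281--300, 2008.

\bibitem[EN13]{EN} J.~Erickson and A.~Nayyeri. Tracing compressed curves in triangulated surfaces. \emph{Discrete Comput. Geom.}, 49:823--863, 2013.

\bibitem[GT11]{GT} V.~Gadre and C.-Y. Tsai. Minimal pseudo-Anosov translation lengths on the complex of curves. \emph{Geom. Topol.}, 15:1297--1312, 2011.

\bibitem[GS19]{GS} S.~Gou\"ezel and V.~Shchur. A corrected quantitative version of the Morse lemma. \emph{J. Funct. Anal.}, 277:1258--1268, 2019.

\bibitem[Hem01]{He} J.~Hempel. 3-manifolds as viewed from the curve complex. \emph{Topology}, 40:631--657, 2001.

\bibitem[HPW15]{HPW} S.~Hensel, P.~Przytycki and R.~C.~H. Webb. 1-slim triangles and uniform hyperbolicity for arc graphs and curve graphs. \emph{J. Eur. Math. Soc.}, 17:755--762, 2015.

\bibitem[IJK14]{IJK} A.~Ido, Y.~Jang and T.~Kobayashi. Heegaard splittings of distance exactly $n$. \emph{Algebr. Geom. Topol.}, 14:1395--1411, 2014.

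\bibitem[Lac24]{La} M.~Lackenby. Some fast algorithms for curves in surfaces. arXiv:2401.16056.

\bibitem[LPVV01]{LPVV} F.~Lazarus, M.~Pocchiola, G.~Vegter and A.~Verroust. Computing a canonical polygonal schema of an orientable triangulated surface. In \emph{Proc. 17th Symposium on Computational Geometry}, 80--89, 2001.

\bibitem[Lea02]{Le} J.~Leasure. \emph{Geodesics in the complex of curves of a surface}. PhD thesis, University of Texas at Austin, 2002.

\bibitem[MM99]{MM1} H.~A. Masur and Y.~N. Minsky. Geometry of the complex of curves. I. Hyperbolicity. \emph{Invent. Math.}, 138:103--149, 1999.

\bibitem[MM00]{MM2} H.~A. Masur and Y.~N. Minsky. Geometry of the complex of curves. II. Hierarchical structure. \emph{Geom. Funct. Anal.}, 10:902--974, 2000.

\bibitem[Orl81]{Or} J.~B. Orlin. The complexity of dynamic languages and dynamic optimization problems. In \emph{Proc. 13th ACM Symposium on Theory of Computing}, 218--227, 1981.

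\bibitem[Pen88]{Pe} R.~C. Penner. A construction of pseudo-Anosov homeomorphisms. \emph{Trans. Amer. Math. Soc.}, 310:179--197, 1988.

\bibitem[Sha12]{Sh} K.~J. Shackleton. Tightness and computing distances in the curve complex. \emph{Geom. Dedicata}, 160:243--259, 2012.

\bibitem[Str23]{St} B.~Strenner. Fibrations of 3-manifolds and asymptotic translation length in the arc complex. \emph{Algebr. Geom. Topol.}, 23:4087--4142, 2023.

\bibitem[Web15a]{We1} R.~C.~H. Webb. Combinatorics of tight geodesics and stable lengths. \emph{Trans. Amer. Math. Soc.}, 367:7323--7342, 2015. Numbering as in arXiv:1305.3566.

\bibitem[Web15b]{We2} R.~C.~H. Webb. Uniform bounds for bounded geodesic image theorems. \emph{J. Reine Angew. Math.}, 709:219--228, 2015.

\end{thebibliography}

\end{document}
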